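\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=25mm]{geometry}
\usepackage[hidelinks]{hyperref}
\allowdisplaybreaks[1]
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\numberwithin{equation}{section}
\theoremstyle{remark}\newtheorem*{remark}{Remark}
\newcommand{\T}{\mathbb T}
\newcommand{\Sb}{\mathbb S}
\newcommand{\Pj}{\mathbb P}
\newcommand{\diver}{\operatorname{div}}
\newcommand{\NS}{\operatorname{NS}}
\newcommand{\cW}{\mathcal W}
\newcommand{\cM}{\mathcal M}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\norm}[2]{\left\|#1\right\|_{#2}}
\begin{document}

\title{\bfseries Non-uniqueness of Leray--Hopf solutions\\ to the incompressible Navier--Stokes equations\\ with zero initial data and smooth force}
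\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the incompressible Navier--Stokes equations on $\T^d$, $d\ge3$. We construct a force that is $C^\infty$ in space and time, and two distinct Leray--Hopf solutions that start from rest and are driven by this force. Both satisfy the energy equality. In three dimensions they are smooth except at one point of space-time, and they separate immediately after the singular time. Earlier examples of non-uniqueness in this class need a singular datum or a singular force. We first continue a collapsing vortex through its singularity while keeping the force smooth. We then show that, after a smooth perturbation of this solution, the linearized equations have a nonzero smooth solution that vanishes up to the singular time.
\end{abstract}

\tableofcontents

\section{Introduction}

This paper concerns the forced incompressible Navier--Stokes equations on $\T^d=\mathbb R^d/\mathbb Z^d$:
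\begin{equation}\label{eq:NS}
\begin{cases}
\partial_tu+\diver(u\otimes u)-\Delta u+\nabla p=f,\\
\diver u=0.
\end{cases}
\end{equation}
A Leray--Hopf solution is a weak solution in $C_wL^2\cap L^2H^1$ such that
\begin{equation}\label{eq:energy}
\norm{u(t)}{L^2}^2+2\int_0^t\norm{\nabla u}{L^2}^2\le\norm{u(0)}{L^2}^2+2\int_0^t\langle f,u\rangle .
\end{equation}
Such solutions exist globally by the work of Leray~\cite{Leray} and Hopf~\cite{Hopf}. If the datum and the force are smooth, they all coincide with the classical solution up to its first singular time. The remaining question is whether smooth data determine the flow after that time. Ladyzhenskaya~\cite{Lad} regarded determinism as the central problem of the theory.

Outside the Leray--Hopf class, uniqueness is known to fail. Buckmaster and Vicol~\cite{BV} and Cheskidov and Luo~\cite{CL} proved this by convex integration. Coiculescu and Palasek~\cite{CP} found two solutions, smooth for $t>0$, with one datum in $\mathrm{BMO}^{-1}$. Cheskidov, Dai and Palasek~\cite{CDP} made a solution branch off a classical one by injecting infinite energy from high frequencies. Chen, Liu and Yin~\cite{CLY} showed that solutions that are smooth for $t>0$ and continuous in $\dot B^{-1}_{\infty,q}$ are unique exactly when $q\le2$. For $q>2$ their non-unique data approximate any smooth mean-zero datum, but are not smooth.

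Inside the Leray--Hopf class, Jia and \v Sver\'ak~\cite{JS} reduced non-uniqueness to the instability of a self-similar solution. Albritton, Bru\'e and Colombo~\cite{ABC} obtained two solutions from rest with a force that is singular at the initial time. Hou, Wang and Yang~\cite{HWY}, with computer assistance, and Hou, Qin, Song and Zhang~\cite{HQSZ} treated $f=0$ with data of size $|x|^{-1}$. In each of these results the singularity responsible for the branching is placed in the data.

Recently OpenAI~\cite{OAI} constructed a solution with smooth force that blows up in finite time; Lei and Ren~\cite{LR} gave a simplified proof. An unforced blow-up has been announced by Alp\"oge and Buckmaster, as reported in \cite{LR}. These results describe the flow up to the singular time. Here we go past it, and show that smooth data and a smooth force do not determine the Leray--Hopf solution.

\subsection{Main results}

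\begin{theorem}[Non-uniqueness from rest]\label{thm:main}
Let $d\ge3$. There exist $0<T_*<T$, a force $f\in C^\infty([0,T]\times\T^d)$, and two Leray--Hopf solutions
\[
u^{(1)},u^{(2)}\in C([0,T];L^2(\T^d))\cap L^2(0,T;H^1(\T^d))
\]
of \eqref{eq:NS} with $u^{(1)}(0)=u^{(2)}(0)=0$, which coincide on $[0,T_*]$ and on no longer interval. Both satisfy \eqref{eq:energy} with equality, and $u^{(1)}-u^{(2)}\in C^\infty([0,T]\times\T^d)$. If $d=3$, both are smooth outside the point $(T_*,0)$.
\end{theorem}

The two solutions are smooth perturbations of the following one, after a change of the time variable. For $\mu>0$ put
\[
\NS(u,p)=\partial_tu+\diver(u\otimes u)-\mu\Delta u+\nabla p .
\]

\begin{theorem}[Passage through a singularity]\label{thm:passage}
There exist $\mu>0$, $0<h<1/100$, a divergence-free field $\bar u$ and a pressure $\bar p$ on $\mathbb R\times\mathbb R^3$ with the following properties. They are supported in $|t|+|x|<1/4$ and smooth outside $(0,0)$. The field $\bar u$ is unbounded as $t\uparrow0$ and as $t\downarrow0$, while $\NS(\bar u,\bar p)$ extends smoothly to $\mathbb R\times\mathbb R^3$. With $\mathsf d=|t|+x_1^2+x_2^2+|x_3|^{2/(1-2h)}$,
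\begin{equation}\label{eq:bounds}
|\bar u|\le C\mathsf d^{-1/2-2h},\qquad|\nabla\bar u|\le C\mathsf d^{-1-2h},\qquad
|\partial_{t,x}^k\bar u|\le C_k|t|^{-C_k}.
\end{equation}
\end{theorem}

\begin{remark}
The range of dimensions in Theorem~\ref{thm:main} is sharp, since Leray--Hopf solutions are unique for $d=2$. Our argument uses the force in an essential way. It does not decide uniqueness for smooth data when $f=0$.
\end{remark}

\begin{remark}
The restriction of Theorem~\ref{thm:passage} to $t<0$ is the blow-up theorem of \cite{OAI}. We need a different vortex, defined for both signs of $t$. We therefore give the whole construction, and use no theorem of \cite{OAI,LR}. The ideas taken from those papers are listed below.
\end{remark}

\subsection{Main ideas}

Suppose that $w$ solves the equations linearized at $\bar u+\omega$. Then $\bar u+\omega\pm w$ solve the Navier--Stokes equations with the same force. This observation goes back to Golovkin~\cite{Gol}; see also \cite{DM}. If $\omega$ and $w$ are smooth and vanish for $t\le0$, the common force is smooth by \eqref{eq:bounds}. So we need only linear growth that is faster than every power of $t$.

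At time $t>0$ the vortex $\bar u$ has centrifugal instabilities with growth rate about $t^{-1-h}$. Each of them is transient, and we have no useful upper bound for the linearized flow. We do not need one. Whatever $w$ is at time $t$, a perturbation $\omega$ of size $t^m$ transfers a polynomially small part of it into a growing mode. This forces $\norm w{L^2}$ to double within time $t^{1+h/3}$. Repeating the step and passing to a limit gives
\[
0\not\equiv w,\qquad\norm{w(t)}{L^2}\le C\exp(-ct^{-h/3}).
\]
A discrepancy is also passed from small to large scales in \cite{CP,HQSZ}, by nonlinear mechanisms.

For Theorem~\ref{thm:passage} we follow the strategy of \cite{OAI}. A slender self-similar vortex solves the equations up to the divergence of a stress. If the stress lies in a certain cone, it is supplied by waves that grow from negligible size by the instability of \cite{LS} and are then damped by viscosity. The cone, the five moments, the steep analytic core, the oscillating shear and the auxiliary torus all come from \cite{OAI}. The balance of axial and angular energy in the exterior comes from \cite{LR}. The new point is a profile that contracts for $t<0$ and expands for $t>0$ with an admissible stress throughout. Its outer circulation is essentially $e^{\alpha\Phi}$, where $\Phi$ decreases slowly in the similarity radius and $\alpha$ runs from $1$ to $-1$. This function decreases in time at every fixed point of space, in both phases.

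Section~\ref{sec:principal} constructs the vortex, and Section~\ref{sec:perturb} cancels its stress. Both theorems are proved in Section~\ref{sec:proofs}. Appendix~\ref{app:geometry} contains two lemmas for modifying profiles, and Appendix~\ref{app:exact} contains the exact solutions used near the axis and at infinity.

\paragraph{Notation.}
We use cylindrical coordinates $(r,\theta,z)$, cylindrical components, and $s=r^2/2$. Derivatives $\partial_t,\partial_z$ are taken at fixed $s$. The Leray projection is $\Pj$, and $\nabla^{\rm sym}$ is the symmetric gradient. For an axisymmetric symmetric tensor $E$,
\begin{equation}\label{eq:div}
\begin{gathered}
(\diver E)_r=\partial_rE_{rr}+\frac{E_{rr}-E_{\theta\theta}}r+\partial_zE_{rz},\\
(\diver E)_\theta=\frac{\partial_r(r^2E_{r\theta})}{r^2}+\partial_zE_{\theta z},\qquad
(\diver E)_z=\frac{\partial_r(rE_{rz})}r+\partial_zE_{zz}.
\end{gathered}
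\end{equation}
We write $E^\flat=(E_{r\theta},E_{rz})$, and identify such a pair with the symmetric tensor having no other entries.

\section{Construction of the principal part}\label{sec:principal}

\subsection{Profiles}

Let $0\le h<1/100$, $D=1/2-h$ and $\mu\ge0$. A function has degree $k$ if it is multiplied by $\lambda^k$ under $(s,z,t)\mapsto(\lambda s,\lambda^Dz,\lambda t)$. Let $q(z,t)$ have degree one and equal $1$ on the closed curve
\[
\Sb=\{t^2+z^4=1\}.
\]
Then $q$ is analytic off the origin and $q\ge|t|$. Put $X=s/q$. We regard functions of a given degree as functions of $X$ and of a point of $\Sb$. Estimates for them are understood on $q=1$.

A \emph{profile} consists of smooth functions $\Omega>0$ and $W$ on $X\ge0$, and $P_0(z,t)$, of degrees $-1-h$, $-1/2-h$ and $-1-2h$. Put $\Gamma=r^2\Omega$ and define five moments by
\[
(\psi,M_1,M_2,M_3,M_4)=\int_0^s(W,\ \Gamma,\ W\Gamma,\ W^2-s\Omega^2,\ \Omega^2)\,ds .
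\]
The velocity is $-r^{-1}\psi_ze_r+r\Omega e_\theta+We_z$, the pressure is $P=P_0+M_4$, and $D_t=\partial_t+W\partial_z-\psi_z\partial_s$. Define the flux $I=(I_\theta,I_z)$ by
\begin{equation}\label{eq:flux}
\begin{aligned}
r^2I_\theta&=-\int_0^sD_t\Gamma\,ds=-\partial_tM_1-\partial_zM_2+\psi_z\Gamma,\\
rI_z&=-\int_0^s(D_tW+P_z)\,ds=-\partial_t\psi-\partial_z(M_3+sP)+\psi_zW .
\end{aligned}
\end{equation}
The shear $v$, the number $\kappa$ and the stress $R$ are given by
\[
v=-\frac{(r\Omega_r,W_r)}\Omega=a(1,\sigma),\qquad\kappa=a(1+\sigma^2),\qquad J=\frac I\Omega,\qquad R=\Omega(J-\mu v).
\]
Thus
\begin{equation}\label{eq:slender}
\begin{gathered}
D_t\Gamma-2\mu s\Gamma_{ss}=-\partial_s(r^2R_\theta),\qquad P_s=\Omega^2,\\
D_tW+P_z-2\mu(sW_s)_s=-\partial_s(rR_z).
\end{gathered}
\end{equation}
These are the axisymmetric equations $\NS=-\diver R$ without the terms of relative size $q^{2h}$.

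A profile is \emph{weakly admissible} at a point if $a>0$ and, with $\bar\kappa=\max\{\kappa,2\}$,
\begin{equation}\label{eq:cone}
\sqrt{(\bar\kappa-2)/2}\;|J_z-\sigma J_\theta|<J_\theta+\sigma J_z-\mu\bar\kappa .
\end{equation}
It is \emph{admissible} if also $\kappa>2$. In that case \eqref{eq:cone} reads
\begin{equation}\label{eq:cone2}
\sqrt{(\kappa-2)/2}\;|R\cdot v^\perp|<R\cdot v .
\end{equation}
It is \emph{uniformly admissible} on a set if $v$ stays in a compact subset of $\{a>0,\ \kappa>2\}$ and the ratio of the two sides of \eqref{eq:cone2} stays away from $1$.

We shall often use the following consequence of \eqref{eq:flux}. On compact subsets of $X>0$, the flux depends continuously on $h$, on $(\Omega,W)$ in $C^0$, and on $P_0$ and the moments in $C^0_XC^1(\Sb)$. No radial derivative of $\Omega$ or $W$ is involved.

Let $A>0$, and let $\mathcal H_\gamma$ be as in Lemma~\ref{lem:heat}. The \emph{exterior flow}
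\[
\Gamma^e=A\mathcal H_{-h},\qquad\psi^e=\frac A{1-2h}\mathcal H_D,\qquad P^e=-\int_s^\infty(\Omega^e)^2\,ds
\]
is independent of $z$ and solves $\NS=0$ for $r>0$ and all $t$. The leading powers in $(W^e)^2-s(\Omega^e)^2$ cancel. Put
\[
M_1^e=\frac{As^{1-h}}{1-h}+2\mu\int_0^t(s\partial_s-1)\Gamma^e\,dt,
\]
which is a primitive of $\Gamma^e$. Let $M_2^e$ be the primitive of $W^e\Gamma^e$ that differs from $A^2s^{1/2-2h}/(1-4h)$ by $o(1)$ at infinity. A profile is \emph{matched} if, for a smooth $\Psi(z,t)$ of degree $3/2-2h$,
\begin{equation}\label{eq:match}
(\psi-\psi^e,\ M_1-M_1^e,\ M_2-M_2^e,\ M_3,\ P)\longrightarrow(0,-\Psi_z,\Psi_t,0,0)\qquad(s\to\infty).
\end{equation}

\subsection{The outer profile}

\begin{proposition}[Outer profile]\label{prop:outer}
There are positive constants $h,\mu_0,c_a,A$ and $X_a<1/2<X_*$, and matched profiles depending continuously on $\mu\in[0,\mu_0]$ and independent of $\mu$ for $X\le X_*$, such that:
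\begin{enumerate}
\item[(i)] For $0<X\le2X_a$ we have $W_s=0$, $0<a<1$ and $\Sigma:=-qD_t\log\Gamma\ge c_a$.
\item[(ii)] The profiles are weakly admissible for $X\ge X_a$ and uniformly admissible for $X\ge X_*$. Lemma~\ref{lem:moments} applies on $\cJ=[X_*,2X_*]$.
\item[(iii)] For $X\ge2X_*$, every derivative of $R$ and of $(\Gamma-\Gamma^e,\psi-\psi^e,P-P^e)$ is bounded by $CX^Ce^{-(X/X_*)^{1/8}}$, and $|R|\ge cX^{-1}e^{-(X/X_*)^{1/8}}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Until Step 6 we take $h=\mu=0$. Put $\alpha=-t/q$. On $\Sb$,
\[
z^4=1-\alpha^2,\qquad q_t=-\alpha,\qquad q_z=2z^3,\qquad\alpha_t=-z^4,\qquad\alpha_z=-2\alpha z^3 .
\]

\emph{Step 1. Definition.}
Choose smooth functions $0\le\Theta^-\le\Theta^+$ of $\eta\ge0$ with slopes at most $3/2$ in absolute value, equal to $0$ for $\eta\le\eta_0$ and to $1$ for $\eta\ge n$. Here $0<\eta_0<n$. We require $\Theta^-\le1$, and
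\[
\int_0^n\bigl((\Theta^+)^2-1\bigr)e^{-2\alpha\eta}\,d\eta>0\qquad(|\alpha|\le1).
\]
To achieve this, let $\Theta^+$ follow $3\eta/2$ closely on a long interval and then descend to $1$. The case $\alpha=1$ holds because $\int_0^\infty(\frac94\eta^2-1)e^{-2\eta}d\eta=\frac1{16}$. It implies the others, since the integrand changes sign once. Put $\Theta=\Theta^-+\beta(\Theta^+-\Theta^-)$. The equation
\begin{equation}\label{eq:beta}
\int_0^n(\Theta^2-1)e^{-2\alpha\eta}\,d\eta=0
\end{equation}
has a unique root $\beta_0(\alpha)\in(0,1)$, which is simple and smooth in $\alpha$. Let $K=n+2+\sup|\beta_0'|\sup\Theta^+$. Choose $\bar\Phi>0$ with $\bar\Phi'<0$, equal to $K-\eta$ on $[0,n]$ and to $e^{-\eta}$ for large $\eta$.

The remaining parameters are chosen in the order $\delta_1,A,n_*,L$. The first is small and the others are large. Let $G(X)$ be smooth and concave, with $G(0)=0$, $G''(0)<0$, and $G=1$ for $X\ge1$. Let $H(X)=X$ on $[0,1]$, with
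\[
0\le H'\le1,\qquad X(1+\log X)|H''|\le\delta_1\quad(X\ge1),\qquad H'=0\quad(X\ge X_1).
\]
This is possible for large $X_1=X_1(\delta_1)$, since $\int^\infty dX/(X\log X)=\infty$. Let $\psi_0=2z\chi(\alpha)$, where $\chi$ increases from $0$ for $\alpha\le-1/8$ to $1$ for $\alpha\ge-1/16$. Define
\begin{equation}\label{eq:ansatz}
\begin{gathered}
\eta=\frac{\log(1+X)}L,\qquad X_*=e^{n_*L},\qquad\Phi=\bar\Phi(\eta)e^{-((1+X)/X_*)^{1/8}},\qquad g=e^{\alpha\Phi},\\
\Gamma=AG\,\partial_X(Xg),\qquad\psi=\psi_0H+A\sqrt s\,\Theta g,\qquad P=-\int_s^\infty\Omega^2\,ds .
\end{gathered}
\end{equation}
The decisive property of $g$ is
\[
\rho:=-\partial_t\log g=z^4\Phi+\alpha^2|X\Phi_X|>0 .
\]
Moreover $\limsup_{L\to\infty}\sup_X(|X\Phi_X|+|(X\partial_X)^2\Phi|)\le C\bar\Phi(n_*)$, which is small.

We choose $\beta$ on $\Sb$ so that $M_3(\infty)=0$. For large $L$,
\[
M_3(\infty)=\frac{A^2}4\int_0^\infty\Bigl([(1+2X\partial_X)(\Theta g)]^2-G^2[(1+X\partial_X)g]^2\Bigr)\frac{dX}X+\psi_0^2\int_0^{X_1}H'^2\,dX .
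\]
The first integral depends only on $(\alpha,\beta)$. Divided by $Le^{2K\alpha}$, it converges smoothly to the left side of \eqref{eq:beta}. Hence $\beta=\beta_L(\alpha)+O(A^{-2}L^{-1})$ with derivatives, where $\beta_L\to\beta_0$. On $\eta_0\le\eta\le n$ this gives
\[
|\partial_t\Theta|\le\frac{3/2+CA^{-2}}L+(K-n-1)z^4,\qquad
\rho\ge(1-o(1))\Bigl(\frac1L+(K-n-1)z^4\Bigr).
\]
Elsewhere $\partial_t\Theta=0$. So $|\partial_t\Theta|\le1.7\rho$ everywhere.

\emph{Step 2. Bounded $X$.}
As $L\to\infty$, the profile converges smoothly on bounded sets to $\Gamma=Ae^{K\alpha}G$, $\psi=\psi_0H$. For this limit $D_tX=-H\partial_z\psi_0+\alpha X$ and $D_t\alpha=-z^4(1+4\alpha\chi H')$. Since $H=X$ on the support of $G'$,
\[
\Sigma=(\partial_z\psi_0-\alpha)\frac{XG'}G+Kz^4(1+4\alpha\chi H').
\]
Here $\partial_z\psi_0-\alpha\ge2\chi-\alpha\ge1/16$ and $1+4\alpha\chi H'\ge1/2$. Together with $G''(0)<0$, this proves (i) for a fixed $X_a$ and large $L$. It also gives $I_\theta>0$ for $X>0$, and $I_\theta\ge cA(X^{-1}+z^4)$ for $X\ge1$, with $c=c(K)$.

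Outside $[1,X_1]$ the limit has $\sigma=0$ and $0<a\le2$, so it is weakly admissible. On $[1,X_1]$ it has $a=2$. When $a=2$, $\mu=0$ and $I_\theta>0$, condition \eqref{eq:cone} is equivalent to
\begin{equation}\label{eq:a2}
1+2\sigma I_z/I_\theta-\sigma^2>0 .
\end{equation}
The swirl contributes $-A^2e^{2K\alpha}(\frac14\log X+\text{const})$ to $M_3+sP$. Therefore
\[
|rI_z|\le C_KA^2|z|^3(1+\log X)+C_{X_1},\qquad|\sigma|\le C_KA^{-1}r^3|zH''| .
\]
So $\sigma$ is small and $|\sigma I_z|\le C_K\delta_1Az^4+C_{K,X_1}A^{-1}$. This proves \eqref{eq:a2}. Weak admissibility on each compact subset of $X>0$ follows for large $L$. From now on, constants may depend on all parameters except $L$.

\emph{Step 3. The range $X\ge X_1$, $\eta\le\eta_0$.}
Here $\sigma=0$ and $a=2+O(1/L)$. By \eqref{eq:flux},
\[
r^2I_\theta=AXg\rho+k_L+H(X_1)\,\partial_z\psi_0\,(\Gamma-Ae^{K\alpha}),
\]
where $k_L$ is independent of $X$. It converges as $L\to\infty$, and the limit is positive at $z=0$ by Step 2. The last term is $O(L^{-1}\log X)$. So for $X\ge X_2$, with $X_2$ independent of $L$,
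\[
I_\theta\ge c(X^{-1}+z^4+L^{-1}).
\]
In this range $I_z$ is odd in $z$, and $|rI_z|\le C|z|\log X$. Since $z^2X^{-1/2}\le X^{-1}+z^4$,
\[
(\bar\kappa-2)I_z^2\le CX^{-1/2}(\log X)^2I_\theta^2 .
\]
This gives \eqref{eq:cone} after enlarging $X_2$. Step 2 covers $X\le X_2$.

\emph{Step 4. The range $\eta\ge\eta_0$, $X\le2X_*$.}
Here $\rho\ge c/L$ and $X$ is exponentially large in $L$. The time derivatives dominate in \eqref{eq:flux}:
\[
I=\frac{Ag\rho}2\Bigl(1,\ \sqrt2\,(\Theta-\partial_t\Theta/\rho)\Bigr)+O(X^{-1/2}\log X).
\]
For large $n_*$ and $L$, the pair $(a,\sigma)$ is as close as we wish to $(2,\Theta/\sqrt8)$. For these values the left side of \eqref{eq:a2} is at least $1+\frac78\Theta^2-1.7\,\Theta\ge\frac16$. So \eqref{eq:cone} holds with a margin independent of $L$. On $\cJ$ we have $\Theta=1$, $g$ is close to $1$, and $\kappa$ is close to $9/4$. In particular Lemma~\ref{lem:moments} applies.

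\emph{Step 5. Matching.}
The first two limits in \eqref{eq:match} are $O(1)$ and the last two vanish. The third, $m_2$, is smooth of degree $1/2$ and size $O(X_*^{1/2})$. Since $|\partial_z^2m_2|\le CX_*^{1/2}|t|^{-1/2}$, the function $\int_0^tm_2\,dt$ is $C^2$ off the origin, with norm $O(X_*^{1/2})$ on $\Sb$. Choose a smooth $\Psi$ within distance $1$ of it in $C^2(\Sb)$. In the normalization of Lemma~\ref{lem:moments}, all defects in \eqref{eq:match} are then $O(X_*^{-1/2})$ in $C^1(\Sb)$. We remove them by that lemma. This changes $I$ and $v$ by $O(X_*^{-1/2})$ on $\cJ$ and changes nothing for $X\le X_*$.

\emph{Step 6. Positive $h,\mu$ and the tail.}
On $q=1$, add $\chi_*(\Gamma^e-A)$ to $\Gamma$ and $\chi_*(\psi^e-A\sqrt s)$ to $\psi$, where $\chi_*(X)$ rises from $0$ to $1$ on $\cJ$. Extend these functions, $P_0$ and $\Psi$ with the degrees corresponding to $h$. The defects in \eqref{eq:match} tend to zero with $(h,\mu)$, and we remove them by Lemma~\ref{lem:moments}. For $X\ge2X_*$ we then have
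\[
M_1-M_1^e+\Psi_z=Asq^{-h}(g-1),\qquad\psi-\psi^e=A\sqrt s\,q^{-h}(g-1).
\]
The exterior flow contributes nothing to $R$, and the two terms containing $\Psi$ cancel. Write $M_2$, $M_3$ and $P$ as integrals from infinity. Each derivative of $\Phi$ costs at most $C(X/X_*)^{1/8}$, so
\[
R=-\frac A2\,\partial_t\bigl(q^{-h}(g-1)\bigr)\,(1,\sqrt2)+O\bigl(X^{-1/2}(X/X_*)^{1/4}\Phi\bigr).
\]
The error is $O(X_*^{-1/2}\Phi)$. Now $q_t=-\alpha(1+O(h))$, $\alpha_t=-z^4(1+O(h))$ and $\rho\ge c\Phi$. Hence $-\partial_t(q^{-h}(g-1))=g\rho(1+O(h))$. The computation of Step 4 with $\Theta=1$ gives uniform admissibility, and (iii) follows. Fix $L$. On $X\le2X_*$, (i) and (ii) persist for small $h,\mu$ by continuity. Fix such an $h>0$.
\end{proof}

\subsection{The core}

Near the axis $J_\theta=O(X)$, so \eqref{eq:cone} fails there when $\mu>0$. We replace this region by a stress-free core. Given $\delta_0>0$ and a smooth $X_0>0$ on $\Sb$, put
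\[
\zeta^2=\exp\Bigl(-\frac{\delta_0}{\log(X/X_0)}-\Bigl(\frac X{X_*}\Bigr)^{1/8}\Bigr)\quad(X>X_0),\qquad\zeta=0\quad(X\le X_0).
\]
As a function of $X$, the weight $\zeta$ first increases and then decreases. We write $F=O_*(\zeta^2)$ if every derivative of $F$ is bounded by $C\zeta^2(1+|\log\zeta|)^C$, with $C$ depending on the derivative.

\begin{proposition}[Admissible profile]\label{prop:profile}
There are $\mu>0$, $\delta_0$, $X_0$ and a profile that equals a core from Lemma~\ref{lem:core} for $X\le X_0$ and is uniformly admissible for $X>X_0$. It differs by $O_*(\zeta^2)$ from the core near $X_0$, and from the exterior flow near infinity. Moreover,
\[
R=O_*(\zeta^2),\qquad|R|\ge c\,\zeta^2(1+|\log\zeta|)^{-C},
\]
and Lemma~\ref{lem:moments} applies on $\cJ$.
\end{proposition}

\begin{proof}
A superscript $o$ refers to Proposition~\ref{prop:outer}. We choose, in this order, the axis data, a large $\Lambda$, a small $\mu$ and a small $\delta_0$.

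\emph{Step 1. Axis data.}
Take analytic $\Omega_0,W_0,P_0$ close in $C^2(\Sb)$ to the axis values of the outer profile. The field $q(\partial_t+W_0\partial_z)$ commutes with the dilations, so it induces an analytic field $\mathsf v\,\partial_\varsigma$ on $\Sb$, where $\varsigma$ is arc length. At both points with $t=0$ it increases $t/q$. Hence $\mathsf v$ takes both signs, and it has finitely many zeros, all with $t\ne0$. After a small change of $P_0$, the function
\[
Q=-(\partial_tW_0+W_0\partial_zW_0+\partial_zP_0)
\]
is nonzero at these zeros. Choose an analytic $\mathsf g>0$ with $\int_\Sb\mathsf v\mathsf g=0$, and $\phi\ge1$ of degree zero with $\partial_\varsigma\phi=-\mathsf v\mathsf g$. Then
\[
S:=-q(\partial_t+W_0\partial_z)\phi=\mathsf v^2\mathsf g,\qquad|\partial_\varsigma\phi|+|\partial_\varsigma S|\le C\sqrt S .
\]
Fix $\delta_2>0$ such that $Q\ne0$ where $S\le20\delta_2$.

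Put $y=\Lambda X/\mu$. On bounded ranges of $y$, Lemma~\ref{lem:core} gives a core with $R=0$ and
\[
\Omega^c=\Omega_0e^{\Lambda\phi}\bigl(\mathcal B(Sy)+O(\Lambda^{-1})\bigr),\qquad(W^c,P^c)=(W_0,P_0)+O(\Lambda^{-1}).
\]
In terms of Bessel functions, $\mathcal B(x)=2\mathrm J_1(\sqrt{2x})/\sqrt{2x}$ and $(x\mathcal B)'=\mathrm J_0(\sqrt{2x})$. Thus $\mathcal B>0$ on $[0,5]$ and $(x\mathcal B)'<0$ on $[3.6,4]$. Define $X_0$ by $y=4/(S+\delta_2)$. Then
\begin{equation}\label{eq:edge}
a^c>2\quad\text{at }X=X_0\text{ wherever }S\ge10\delta_2 .
\end{equation}

\emph{Step 2. A continuous extension.}
Let $B=100/c_a$. On $X_0\le X\le2X_a$ set
\[
\log\Omega=\log\Omega^o+\vartheta\bigl(\log(X/\mu)\bigr)\,\log\frac{\Omega^c}{\Omega^o}\Big|_{X_0},\qquad\sigma=\chi_1(S)\,\chi_2(X/\mu)\,Q|_\Sb .
\]
Here $\vartheta$ equals $1$ for $X\le3B\mu$ and then decreases to $0$, with $|\vartheta'|\le\Lambda^{-2}$. The cutoff $\chi_1$ falls from $1$ to $0$ on $[10\delta_2,20\delta_2]$, and $\chi_2$ does so on $[B,2B]$. Determine $W$ from $W_r=-a\sigma\Omega$ and continuity at $X_0$. Call the resulting shear $v^+$.

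For small $\mu$ we have $0<a^o\le a\le a^o+C/\Lambda$, and $a=O(\mu)$ where $\sigma\ne0$. So $\kappa<2$, and $W=W_0+O(\Lambda^{-1})$ with derivatives along $\Sb$. Consequently $-qD_t(\Lambda\phi)=\Lambda S+O(\sqrt S)$. The factor $\mathcal B$ contributes $O(\sqrt S+\Lambda^{-1})$ to $\Sigma$, and $\vartheta'$ contributes $O(\Lambda^{-1})$. Since $C\sqrt S\le\Lambda S/10+C'/\Lambda$,
\begin{equation}\label{eq:Sigma}
\Sigma\ge\tfrac12c_a+\tfrac9{10}\vartheta\Lambda S\qquad(0<X\le2X_a),
\end{equation}
where $\vartheta=1$ in the core. By \eqref{eq:flux},
\[
J_\theta=\frac1\Gamma\int_0^X\Sigma\Gamma\,dX,\qquad X\partial_XJ_\theta+(1-a/2)J_\theta=X\Sigma .
\]
In particular $a^c=J_\theta/\mu>0$ in the core. So $\Gamma/X$ is decreasing, and $J_\theta\ge c_aX/4>2\mu$ for $X\ge B\mu$.

Now let $X_0\le X\le2B\mu$. If $S\ge10\delta_2$, then $X\Sigma>3\mu$ by \eqref{eq:Sigma}. The inequality $J_\theta>2\mu$ therefore propagates from \eqref{eq:edge}. If $S\le20\delta_2$, we use $I_z=\frac r2(Q+O(\Lambda^{-1}))$. It shows that $J_z$ has the sign of $Q$ and $|J_z|\ge c_\Lambda\sqrt\mu$, whereas $J_\theta\le C_\Lambda\mu$. For small $\mu$ we conclude that
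\begin{equation}\label{eq:two}
J\cdot v^+>2\mu a^+\quad(X_0\le X\le2X_a),\qquad\kappa^c=\frac{|J|^2}{\mu J_\theta}>2\quad(X=X_0).
\end{equation}
When $\kappa\le2$, condition \eqref{eq:cone} is the linear inequality $J\cdot v>2\mu a$. So the extension is weakly admissible.

\emph{Step 3. Smoothing the corner.}
Put $x=\log(X/X_0)$. Starting from the core at $x=0$, integrate the shear
\[
v=(1-k)v^c+k\lambda v^+ .
\]
Here $k$ is a nondecreasing function of $x/\delta_0$, equal to $e^{-\delta_0/x}$ near $0$ and to $1$ for $x\ge\delta_0$. The factor $\lambda$ equals $\delta_0$ for $x\le\delta_0$ and rises to $1$ on $[\delta_0,2\delta_0]$. As $\delta_0\to0$, the flux converges uniformly to that of Step 2. So weak admissibility holds for $x\ge\delta_0$.

For $0<x\le\delta_0$, the profile differs from the core by $O(xk)$, and so do the moments in $C^1(\Sb)$. Hence
\[
J=\mu v^c+O(xk),\qquad R=\mu\Omega k\,(v^c+O(\delta_0)).
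\]
By \eqref{eq:two}, both $v^c$ and $v^+$ satisfy $J\cdot v>2\mu a$. This settles the points where $\kappa\le2$. Where $\kappa>2$, the coefficient $1-k$ is bounded below independently of $\delta_0$. There the angle between $R$ and $v$ is $O(\delta_0)$, which gives \eqref{eq:cone2}. The same formulas give uniform admissibility and the stated bounds near $x=0$.

\emph{Step 4. Gluing.}
On $[X_a,2X_a]$ the new profile and its moments are as close to the outer ones as we wish. Indeed, $\vartheta$ is supported in $X\le C_\Lambda\mu$, and $\Omega\le C_\Lambda$ there. Interpolate to the outer profile on this interval, and restore \eqref{eq:match} by Lemma~\ref{lem:moments}. By continuity, uniformly in $\mu\le\mu_0$, the result is weakly admissible for all $X>X_0$. Its stress is unchanged for $X\ge2X_*$.

Finally apply Lemma~\ref{lem:loop} on $(1+\delta)X_0\le X\le X_*$, with $\delta$ small. Let $(\mathcal A_1,\mathcal A_2)$ be the mean-zero periodic primitive of $\tilde v-v$. For large $N$, replace $(\log\Omega,W)$ by
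\[
\Bigl(\log\Omega-\frac1{2N}\mathcal A_1(\cdot,N\log X),\ \ W-\frac{r\Omega}{2N}\mathcal A_2(\cdot,N\log X)\Bigr).
\]
The new shear is $\tilde v(\cdot,N\log X)+O(1/N)$. The profile and the moments change by $O(1/N)$, with all derivatives along $\Sb$. Restore \eqref{eq:match} once more. The profile is now admissible for $X>X_0$. Uniformity follows from compactness and the estimates at the two ends.
\end{proof}

\subsection{Residual estimates}

From now on $q$ is small, $\varepsilon=q^{h/4}$ and $\ell=\log(1/q)$. We measure lengths in the unit $q^{1/2}$ and times in the unit $q^{1+h}$. Velocities, stresses and forces are thus measured in $q^{-1/2-h}$, $q^{-1-2h}$ and $q^{-3/2-2h}$. In these units the viscosity, the radial velocity and $R$ have size $\varepsilon^4$. The notation $O_*$ now refers to the derivatives $q^{1/2}\partial_r$, $q^D\partial_z$ and $q\partial_t$.

\begin{proposition}[Principal part]\label{prop:principal}
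For small $q>0$ there is a smooth axisymmetric pair $(U,P)$ with $\diver U=0$ and
\[
\NS(U,P)=-\diver(R+E_0),\qquad E_0=\varepsilon^8O_*(\zeta^2).
\]
It differs from the profile of Proposition~\ref{prop:profile} by $O(\varepsilon^8)$ with all normalized derivatives, and equals it for $X\ge2X_*$.
\end{proposition}

\begin{proof}
Lemma~\ref{lem:core} gives an exact solution whose $(\psi,\Gamma,P)$ differ from those of the core by a relative amount $O(\varepsilon^8)$. Multiply the differences by a cutoff equal to $1$ near $X\le X_0$, and add them to the profile. Add to $\Gamma$ a bump of the same size on $\cJ$, so that the total change of $\Gamma$ has zero integral in $s$.

Let $F=\NS(U,P)+\diver R$. It vanishes for $X\le X_0$. By \eqref{eq:slender}, it has size $\varepsilon^8$ in the radial component and $\varepsilon^{12}$ in the others. Near $X_0$ subtract the equations of the exact core, and near infinity those of the exterior flow. Each remaining term contains a factor $O_*(\zeta^2)$. Thus $F_r=\varepsilon^8O_*(\zeta^2)$ and $F_\theta,F_z=\varepsilon^{12}O_*(\zeta^2)$.

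Write $F_\theta,F_z$ in conservation form, and subtract \eqref{eq:slender}. The changes of $\Gamma$ and $W$ have zero integral in $s$, so the time derivatives integrate to zero. Hence $\int F_\theta r^2dr$ and $\int F_zr\,dr$ are $z$-derivatives of functions of size $\varepsilon^8$. We account for them by bumps on $\cJ$ in the $\theta z$ and $zz$ entries of $E_0$. Radial integration in \eqref{eq:div} then defines $E_0^\flat$. The integrals can be taken from either end, so they keep the weight. Finally, the $\theta\theta$ entry is chosen to satisfy the radial equation.
\end{proof}

\section{Construction of the perturbations}\label{sec:perturb}

In this section $\Omega$ and $W$ refer to $U$, and $\mathcal L$ is the linearization of $\NS(\cdot,0)$ at $U$. A function is \emph{negligible} if each of its derivatives is $O(q^N)$ for every $N$.

\subsection{Waves and means}

Choose a partition $\sum_c\chi_c(r,z,t)^2=1$. Each $\chi_c$ is supported in a cell $c$ of some level $j$, on which $q\asymp2^{-j}$ and $(\log r,2^{jD}z,2^jt)$ varies by at most $j^{-C_1}$. Each cell meets boundedly many others, and the normalized derivatives of $\chi_c$ are bounded by powers of $\ell$ for $X\ge X_0$.

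Call a cell \emph{active} if it meets $\{\zeta\ge e^{-\ell^2}\}$. For large $C_1$, active cells lie in
\[
\mathcal Z=\{\zeta\ge e^{-2\ell^2}\}\subset\{X_0<X\le C\ell^{16}\},
\]
and $v$, $R/|R|$ and $\log\Omega$ vary by $O(\ell^{-40})$ on each of them. A \emph{label} is a pair $\iota=(c,\pm)$ with $c$ active.

To separate waves with different labels, we let functions depend on an auxiliary variable $Y\in\mathbb R^2$. In all differential operators we replace $\partial_r$ by $\partial_r+\partial_{Y_1}$ and $\partial_t$ by $\partial_t+\partial_{Y_2}$. Setting $Y=(r,t)$ at the end recovers the original operators. In unscaled variables, put
\[
\begin{gathered}
d_j=2^{-j(1/2+h/4)},\qquad T_j=2^{-j(1+h)}j^{20},\qquad\mathcal Q_j=[-d_j,d_j]\times[-T_j,T_j],\\
\mathbb L_j=2^{-n_j}\{(k+l\sqrt2,\ k-l\sqrt2):k,l\in\mathbb Z\},
\end{gathered}
\]
where $n_j$ is the largest integer with $4^{-n_j}\ge C_0d_jT_j$. For large $j$ these lattices increase with $j$. Nonzero points of $\mathbb L_j$ satisfy $|Y_1Y_2|\ge4^{-n_j}$, so the translates of $\mathcal Q_j$ are disjoint if $C_0>4$.

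Give each label of level $j$ a set of boxes $Y_\iota+\mathbb L_j+\mathcal Q_j$. We can arrange that labels with intersecting cells have disjoint boxes. Indeed, choose the $Y_\iota$ successively, in order of level. The centres forbidden by earlier choices have area at most $Cd_jT_j$ in $\mathbb R^2/\mathbb L_j$, which is less than the total area for large $C_0$.

Near a given $(r,z,t)$, all our functions are periodic under one $\mathbb L_j$ with $2^{-j}\asymp q$. We denote the average in $Y$ by $\langle\cdot\rangle$. Nonzero points $(k_1,k_2)$ of the dual lattice satisfy $|d_jk_1|\,|T_jk_2|\ge c$. By Fourier series, $d_j\partial_{Y_1}$ and $T_j\partial_{Y_2}$ are therefore invertible on functions of mean zero, uniformly in $j$, with a loss of four derivatives.

Fix a label, and evaluate $r_c,\Omega_c,v,\kappa$ at a point of its cell. Let $\mathbf m=v/|v|$ and $\mathbf n=\mathbf m^\perp$, regarded as vectors in the $(e_\theta,e_z)$-plane. On each box let $Y'$ be the coordinate $Y_2$ measured from the centre, and put
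\[
\tau=\Omega_cY',\qquad\mathsf L=\Omega_cT_j\in[\ell^2,C\ell^{20}],\qquad x(\tau)=x_\iota\Bigl(1+\frac\tau{2\mathsf L}\Bigr),\qquad x_\iota=\pm x_* .
\]
The constant $x_*\ge1$ is fixed below. Define
\[
\gamma(x)=\mathbf m_\theta\sqrt{\frac{2(\kappa-2)}{1+x^2}},\qquad\nu=\frac{\gamma(x_*)}{1+x_*^2},\qquad
\mathcal E_\iota(\tau)=\exp\int_0^\tau\bigl(\gamma(x)-\nu(1+x^2)\bigr)d\tau .
\]
The integrand vanishes at $0$ and has derivative $\asymp-1/\mathsf L$. Hence
\begin{equation}\label{eq:gauss}
e^{-C\tau^2/\mathsf L}\le\mathcal E_\iota\le e^{-c\tau^2/\mathsf L}\qquad(|\tau|\le\mathsf L).
\end{equation}
The phase is
\begin{equation}\label{eq:phase}
\varphi_\iota=k\bigl[x_\iota r+\tilde n_\theta r_c(\theta-\Omega Y')+\tilde n_z(z-WY')\bigr],\qquad
\mu k^2=\nu\Omega_c,\qquad\tilde n=\mathbf n+\frac{x_\iota\mathbf m}{2\mathsf L|v|}.
\end{equation}
In our units $k$ has size $\varepsilon^{-2}$, up to powers of $\ell$. We change $\tilde n_\theta$ by $O(1/(kr_c))$ so that $k\tilde n_\theta r_c\in\mathbb Z$. Differentiation gives
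\begin{equation}\label{eq:eikonal}
\xi:=\frac{\nabla\varphi_\iota}k=x(\tau)e_r+\mathbf n+O(\mathsf L^{-1}),\qquad\partial_\tau\xi=O(\mathsf L^{-1}),\qquad
(\partial_t+U\cdot\nabla)\varphi_\iota=O(\varepsilon^2\ell^C).
\end{equation}

Let $\mathcal D$ denote any product of the operators
\[
q^{1/2}\partial_r,\qquad q^D\partial_z,\qquad q\partial_t,\qquad\varepsilon q^{1/2}\partial_{Y_1},\qquad q^{1+h}\partial_{Y_2},
\]
the first three taken at fixed $Y$. We use two classes of real fields of \emph{order} $m$.
\begin{itemize}
\item $\cM^m$ consists of axisymmetric fields supported in $\mathcal Z$ with $|\mathcal DV|\le C\varepsilon^m\ell^C\zeta^2$.
\item $\cW^m$ consists of sums $\sum_\iota\sum_{0<|l|\le C}b_{\iota l}e^{il\varphi_\iota}$. The amplitudes are axisymmetric, are supported in the cell and the boxes of $\iota$, and satisfy $|\mathcal Db_{\iota l}|\le C\varepsilon^m\ell^C\zeta\mathcal E_\iota$.
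\end{itemize}
Constants may depend on $\mathcal D$ and on the field, but not on the label. On amplitudes and means, $\partial_{Y_1}$ lowers the order by one, $\partial_r$ and $\partial_{Y_2}$ preserve it, and $\partial_z$ and $\partial_t$ raise it by four.

Products of waves with different labels vanish. Every harmonic of our velocity fields will be a curl, so $il\,\nabla\varphi_\iota\cdot b_{\iota l}=-\diver b_{\iota l}$. For such $Z\in\cW^m$, $Z'\in\cW^{m'}$, and for $V\in\cM^{m'}$, this gives
\begin{equation}\label{eq:products}
\diver(Z\otimes Z')\in\cW^{m+m'-1}+\diver\cM^{m+m'},\qquad\diver(V\otimes Z+Z\otimes V)\in\cW^{m+m'-2}.
\end{equation}

\subsection{Linear estimates}

\begin{lemma}[Waves]\label{lem:waves}
Modulo negligible terms, the following hold.
\begin{enumerate}
\item[(i)] For $F\in\cW^m$ there are a curl $Z\in\cW^m$ and a pressure $\pi$ with $\mathcal LZ+\nabla\pi+F\in\cW^{m+1}$.
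\item[(ii)] There are real amplitudes $b_\iota$ with the following property. Let $\lambda_\iota(r,z,t)$ be supported in the cell of $\iota$, with $|\mathcal D\lambda_\iota|\le C\varepsilon^m\ell^C\zeta$. Then there are a curl $Z\in\sum\lambda_\iota b_\iota\cos\varphi_\iota+\cW^{m+1}$ of order $m$ and a pressure $\pi$ with $\mathcal LZ+\nabla\pi\in\cW^{m+1}$. Moreover,
\begin{equation}\label{eq:B}
B_\iota:=\tfrac12\langle b_\iota\otimes b_\iota\rangle^\flat
=c_\iota\Bigl(\sqrt{\tfrac12(\kappa-2)(1+x_*^2)}\;\mathbf m-x_\iota\mathbf n+O(\mathsf L^{-1/2})\Bigr),\qquad c_\iota\asymp\mathsf L^{-1/2}.
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\mathcal Kb=(-2\Omega b_\theta,\ (2\Omega+r\Omega_r)b_r,\ W_rb_r)$. For a source $Fe^{il\varphi_\iota}$, consider the ordinary differential equation
\begin{equation}\label{eq:ode}
\Omega_c(\partial_\tau+l^2\nu|\xi|^2)b+\mathcal Kb+\hat\pi\xi=-F,\qquad\xi\cdot b=0 .
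\end{equation}
Given a solution of order $m$, set
\[
Z=\operatorname{curl}\Bigl(\frac{i\,\xi\times b}{lk|\xi|^2}e^{il\varphi_\iota}\Bigr),\qquad\pi=\frac{\hat\pi}{ilk}e^{il\varphi_\iota}.
\]
Then $Z-be^{il\varphi_\iota}$ has order $m+1$. So do the gradient of the pressure amplitude and the viscous term with one derivative on the phase. The remaining viscous terms and the transport of the phase gain two orders. The terms containing $U_r$, $\partial_z$ or $\partial_t$ at fixed $Y$ gain at least three. What is left of $\mathcal LZ+\nabla\pi$ is the left side of \eqref{eq:ode}.

To solve \eqref{eq:ode}, first freeze the coefficients, with $\xi=xe_r+\mathbf n$, and omit the source and the scalar damping. For $b=b_1(e_r-x\mathbf n)+b_2\mathbf m$, the identity $|v|=\kappa\mathbf m_\theta$ gives
\[
(1+x^2)\partial_\tau b_1=2\mathbf m_\theta b_2,\qquad\partial_\tau b_2=(\kappa-2)\mathbf m_\theta b_1 .
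\]
The eigenvalues are $\pm\gamma(x)$, with eigenvectors
\[
b^\pm(x)=e_r-x\mathbf n\pm\sqrt{\tfrac12(\kappa-2)(1+x^2)}\;\mathbf m .
\]
Use the projections of $b^\pm(x(\tau))$ onto $\xi^\perp$ as a basis. By \eqref{eq:eikonal}, the true undamped equation has matrix $\operatorname{diag}(\gamma,-\gamma)+O(\mathsf L^{-1})$. Since $l^2\ge1$ and $|\tau|\le\mathsf L$, the propagator of \eqref{eq:ode} from $\tau'$ to $\tau\ge\tau'$ is bounded by $C\mathcal E_\iota(\tau)/\mathcal E_\iota(\tau')$.

For (i), solve with $b=0$ at $\tau=-\mathsf L$. Duhamel's formula preserves the weight $\zeta\mathcal E_\iota$ and loses a power of $\ell$. Differentiating the equation and using the same propagator bound gives the estimates for $\mathcal Db$, by induction. Finally multiply by a cutoff equal to $1$ on $|\tau|\le\mathsf L/2$. The error is negligible by \eqref{eq:gauss}, since $\mathsf L\ge\ell^2$.

For (ii), take $l=1$ and $F=0$. Start at $\tau=-\mathsf L$ from $\mathcal E_\iota(-\mathsf L)$ times the first basis vector. The ratio $\varrho$ of the second coordinate to the first satisfies $\varrho'=-2\gamma\varrho+O((1+\varrho^2)/\mathsf L)$, so $\varrho=O(1/\mathsf L)$. The first coordinate is therefore comparable to $\mathcal E_\iota$. Multiply by a fixed cutoff adapted to the box to obtain $b_\iota$. The function $\mathcal E_\iota^2$ is concentrated on $|\tau|\lesssim\mathsf L^{1/2}$, which gives \eqref{eq:B}.
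\end{proof}

\begin{lemma}[Means]\label{lem:means}
\begin{enumerate}
\item[(i)] If $F\in\cM^m$ and $\langle F\rangle=0$, there are a divergence-free $V\in\cM^m$ and a pressure $\pi$, both of mean zero, with $\mathcal LV+\nabla\pi+F\in\cM^{m+1}$.
\item[(ii)] If $E\in\cM^m$ is a symmetric tensor independent of $Y$, there are a divergence-free $V\in\cM^m$, a pressure $\pi$ and a symmetric $E'\in\cM^{m+4}$, all independent of $Y$, with
\[
\mathcal LV+\nabla\pi+\diver E=\diver(E^\flat+E').
\]
\end{enumerate}
In both cases the stream function of $V$ is supported in $\mathcal Z$.
\end{lemma}

\begin{proof}
(i) Take $V_\theta=-\partial_{Y_2}^{-1}F_\theta$, the stream function $-r\partial_{Y_1}^{-1}\partial_{Y_2}^{-1}F_z$, and $\pi=\partial_{Y_1}^{-1}(2\Omega V_\theta-F_r)$. Then $V_z+\partial_{Y_2}^{-1}F_z$ and $\pi$ have order $m+1$, and $V_r$ has order $m+5$. The viscous term has order $m+2$. The terms of order $m$ cancel.

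(ii) Consider the three integrals
\begin{equation}\label{eq:three}
\int E_{\theta z}r^2\,dr,\qquad\int\Bigl(E_{zz}-\frac{E_{rr}+E_{\theta\theta}}2\Bigr)r\,dr,\qquad\int(E_{\theta\theta}-E_{rr})\frac{dr}r .
\end{equation}
Let $V$ be given by the bumps of Lemma~\ref{lem:moments}, with zero variations of $\psi$ and $M_1$. Then $V$ is supported in $\cJ$. Radial integration shows that $(\partial_t-\mu\Delta)V$ is the divergence of a tensor of order $m+4$. The entries of $U\otimes V+V\otimes U$ with an index $r$ also have order $m+4$. The other entries contribute to \eqref{eq:three} exactly the first variations of $M_2,M_3,M_4$. We choose $V$ so that these cancel \eqref{eq:three}, and add those entries to $E$.

We may thus assume that \eqref{eq:three} vanishes. Put
\[
\pi=-E_{rr}+\int_0^r(E_{\theta\theta}-E_{rr})\frac{dr}r .
\]
It is supported in $\mathcal Z$, and integration by parts gives $\int(E_{zz}+\pi)r\,dr=0$. By \eqref{eq:div}, it remains to add to $E'$ the entries
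\[
E'_{r\theta}=\frac1{r^2}\int_0^r\partial_zE_{\theta z}\,r^2dr,\qquad
E'_{rz}=\frac1r\int_0^r\partial_z(E_{zz}+\pi)\,r\,dr,\qquad E'_{\theta\theta}=r\partial_zE'_{rz}.
\]
Each integral can be taken from either end of $\mathcal Z$, so it keeps the weight $\zeta^2$.
\end{proof}

\subsection{Correction of the residual}

\begin{proposition}[Perturbations of every order]\label{prop:perturb}
For every $m\ge3$ there are divergence-free $Z_m\in\cW^2$, $V_m\in\cM^3$ and a pressure $\pi_m$ such that, modulo negligible terms,
\begin{equation}\label{eq:stage}
\NS(U+Z_m+V_m,\ P+\pi_m)=F+F'+\diver E,
\end{equation}
where
\[
F\in\cW^m,\qquad F'\in\cM^m,\quad\langle F'\rangle=0,\qquad E=\langle E\rangle\in\cM^{m+1},\quad E^\flat\in\cM^{m+2}.
\]
The increments from stage $m$ to stage $m+1$ have order $m$.
\end{proposition}

\begin{proof}
By uniform admissibility and \eqref{eq:B}, we can fix $x_*$ so large that, on every active cell,
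\[
R=y_{c,+}B_{c,+}+y_{c,-}B_{c,-},\qquad y_{c,\pm}\asymp\mathsf L^{1/2}|R| .
\]
Proposition~\ref{prop:profile} gives $|\mathcal Dy_\iota|\le C\ell^Cy_\iota$. Let $Z_3$ be given by Lemma~\ref{lem:waves}(ii) with $\lambda_\iota=\chi_c\sqrt{y_\iota}$, which has order $2$. Let $V_3=0$. The parts of $R$ and $E_0$ in inactive cells are negligible. The flat part $(\cdot)^\flat$ of the mean stress of $Z_3$ equals the rest of $R$ up to order $5$. Together with \eqref{eq:products}, this proves \eqref{eq:stage} for $m=3$.

Assume \eqref{eq:stage}. We make four corrections and recompute the residual after each. An axisymmetric quadratic stress $\mathsf S\in\cM^k$ is always split in the same way: $\langle\mathsf S\rangle$ is added to $E$, and $\diver(\mathsf S-\langle\mathsf S\rangle)\in\cM^{k-1}$ is added to $F'$.
\begin{enumerate}
\item Apply Lemma~\ref{lem:means}(i) to $F'$. The correction has order $m$. Its interaction with the waves lies in $\cW^m$, and its interaction with the means is a stress of order $m+3$. Now $F'\in\cM^{m+1}$.
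\item Apply Lemma~\ref{lem:means}(ii) to $E$. The correction has order $m+1$, so its interactions are one order better. Now $E\in\cM^{m+2}$.
\item Apply Lemma~\ref{lem:waves}(i) to $F$. The correction has order $m$. By \eqref{eq:products} it produces waves of order $m+1$ and a stress of order $m+2$. Now $F\in\cW^{m+1}$, and the orders of $F'$ and $E$ are kept.
\item On each active cell write $-E^\flat=y'_{c,+}B_{c,+}+y'_{c,-}B_{c,-}$. Apply Lemma~\ref{lem:waves}(ii) with $\lambda_\iota=\chi_cy'_\iota/(2\sqrt{y_\iota})$, which has order $m$. The new terms have the same orders as in the third step. The interaction with the leading part of $Z_3$ cancels $E^\flat$ up to a negligible term. All other new stresses have order at least $\min\{m+3,2m\}=m+3$.
\end{enumerate}
This is \eqref{eq:stage} for $m+1$.
\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

\subsection{Passage through the singularity}

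\begin{proof}[Proof of Theorem~\ref{thm:passage}]
Set $Y=(r,t)$ and return to unscaled variables. A derivative then costs at most $q^{-2}$. So the derivatives of order $k$ of the $m$-th increment, and of the $m$-th residual, are bounded by $C_{m,k}q^{mh/4-2k-2}$.

Each velocity increment is a curl plus an axisymmetric swirl. Multiply its potential, its swirl and its pressure by $\chi(q/q_m)$, where $\chi$ is a cutoff equal to $1$ near $0$. Choose $q_m\downarrow0$ so fast that the resulting increments are bounded by $2^{-m}q^{mh/4-2k-5}$ in derivatives of order $k\le m$. Add them to $(U+Z_3,P+\pi_3)$. The sum is locally finite for $q>0$ and divergence-free. Comparing it with stage $m$, for every large $m$, shows that its residual is negligible.

All perturbations vanish for $X\ge C\ell^{16}$. By Proposition~\ref{prop:outer}(iii), the velocity, its potentials and the pressure therefore extend smoothly to $\{q=0,\ r>0\}$. Multiply the potentials, the swirl and the pressure by an axisymmetric cutoff equal to $1$ near $(t,x)=(0,0)$. This defines $(\bar u,\bar p)$. The residual is smooth off the origin and all its derivatives tend to zero there, so it is smooth.

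The bounds \eqref{eq:bounds} hold for $U$ by homogeneity. The perturbations are $O(q^{-1/2-h})$, with gradients $O(\ell^Cq^{-1-h})$, and are supported in $r^2\le Cq\ell^{16}$. So they satisfy \eqref{eq:bounds} as well. At $X=X_0/2$ they vanish and $\bar u_\theta\asymp q^{-1/2-h}$, which proves unboundedness.
\end{proof}

\subsection{Amplification}

Regard $\bar u$ as a field on $\T^3$. Put $\mathsf B_uw=\Pj\diver(u\otimes w+w\otimes u)$. For $t>0$ and a smooth divergence-free $\omega$, we study divergence-free solutions of
\begin{equation}\label{eq:lin}
\partial_tw-\mu\Delta w+\mathsf B_{\bar u+\omega}w=0 .
\end{equation}

\begin{lemma}[Adjoint modes]\label{lem:adjoint}
There is $C$ with the following property. For every $N$ and all sufficiently small $t_1>0$, there are $t_2\in(t_1,t_1+t_1^{1+h/2})$ and a smooth, mean-zero, divergence-free $\Xi$ on $[t_1,t_2]\times\T^3$ such that
\[
\begin{gathered}
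\norm{\Xi(t_1)}{L^2}=1,\qquad\norm{\Xi(t_1)}{C^2}\le t_1^{-C},\qquad\Xi(t_2)=0,\\
\norm{(\partial_t+\mu\Delta-\mathsf B_{\bar u}^*)\Xi}{L^2}\le t_1^N .
\end{gathered}
\]
\end{lemma}

\begin{proof}
Take a cell centred at $t=t_1$, $z=0$, $X=\ell^{17}$. There $\bar u=U$, and $U$ is uniformly admissible. Use the phase \eqref{eq:phase} with $x_\iota=0$, $Y'=t-t_1$ and $\nu=\gamma(0)/2$. Put $\mathsf L=\ell^2$ and $\tau=\Omega_c(t_1-t)\in[-\mathsf L,0]$. Since $\Omega_c\ge t_1^{-1-h}\ell^{-18}$, this time interval has the required length.

We have $-\mathsf B_U^*\Xi=\Pj(U\cdot\nabla\Xi-\sum_i\Xi_i\nabla U_i)$. In the reversed time $\tau$, the principal equation is thus \eqref{eq:ode} with $\mathcal K^{\mathsf T}$ in place of $\mathcal K$. The frozen matrix on $\xi^\perp$ is the transpose of the previous one, so it has eigenvalues $\pm\gamma(0)$. The proof of Lemma~\ref{lem:waves} applies with the envelope $e^{\gamma(0)\tau/2}$, without the weight $\zeta$, and without a cutoff at $\tau=0$.

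Start from the growing solution multiplied by a spatial cutoff for the cell. Apply part (i) of that proof repeatedly; each application gains a factor $\varepsilon$. The cutoff at $\tau=-\mathsf L$ gives a negligible error. At $\tau=0$ the leading term dominates, and its $L^2$ and $C^2$ norms lie between fixed powers of $t_1$. Normalization gives the result.
\end{proof}

\begin{lemma}[Transfer]\label{lem:transfer}
There is $C_2$ such that the following holds for large $N$, with $\tau=N^{-C_2}$. Suppose that $\norm{\bar u(t)}{C^7}\le N$ on $[t_0,t_0+\tau]$. Let $w_0,\Xi$ be divergence-free with $\norm{w_0}{H^6},\norm\Xi{C^2}\le N$, and suppose that $|w_0|\ge1/N$ and $|\nabla^{\rm sym}\Xi|\ge1/N$ at a common point. Then for $0<\lambda\le1$ there is a divergence-free $\omega\in C_c^\infty((t_0,t_0+\tau)\times\T^3)$ with
\[
\norm\omega{C^k_{t,x}}\le C_k\lambda\tau^{-k-1}\qquad(k\ge0),
\]
for which the solution of \eqref{eq:lin} with $w(t_0)=w_0$ satisfies
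\[
|\langle w(t_0+\tau),\Xi\rangle|\ge\lambda^2\tau^2 .
\]
On $[t_0,t_0+\tau]$ we have $\norm w{H^6}\le2N$ and $\norm{w-w_0}{L^\infty}\le N^{-2}$. These two bounds also hold for $\omega=0$.
\end{lemma}

\begin{proof}
We can choose orthonormal vectors $b,\xi$ such that $|w_0\cdot\xi|$ and $|b\cdot\nabla\Xi\,b|$ are at least $c/N$ at the given point. This remains true on a ball of radius $cN^{-2}$. Let $\chi$ be a cutoff for this ball. For large $k$, let $\omega_1,\omega_2$ be curls with leading terms $\chi b\cos(k\xi\cdot x)$ and $\chi b\sin(k\xi\cdot x)$. Since $b\perp\xi$, in $L^2$ we have
\[
\mathsf B_{\omega_1}w_0=-k\chi\,(w_0\cdot\xi)\,b\sin(k\xi\cdot x)+O(N^C).
\]
Integration by parts gives
\[
\langle\mathsf B_{\omega_2}\mathsf B_{\omega_1}w_0,\Xi\rangle=k\int\chi^2(w_0\cdot\xi)(b\cdot\nabla\Xi\,b)\,dx+O(N^C).
\]
Take $k$ to be a fixed power of $N$ for which this has absolute value at least $8$.

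Let $\chi_1,\chi_2$ be bumps of integral one in $(0,\frac12)$ and $(\frac12,1)$. For $\sigma\in\{0,1\}^2$ consider
\[
\omega=\lambda\sum_{i=1}^2\sigma_i\,\chi_i\Bigl(\frac{t-t_0}\tau\Bigr)\omega_i .
\]
Let $\mathsf U_i^{\sigma_i}$ be the propagator of \eqref{eq:lin} over the $i$-th half of the interval. For large $C_2$, energy estimates bound all propagators by $2$ on $H^j$, $j\le6$. They differ from the identity by $O(\tau N^C)$ as maps from $H^{j+2}$ to $H^j$, $j\le4$. This gives the last two bounds of the lemma. By Duhamel's formula,
\[
\mathsf U_i^1-\mathsf U_i^0=-\lambda\tau\bigl(\mathsf B_{\omega_i}+O(\tau N^C)\bigr):H^{j+3}\to H^j,\qquad j=0,3 .
\]
Hence $|\langle(\mathsf U_2^1-\mathsf U_2^0)(\mathsf U_1^1-\mathsf U_1^0)w_0,\Xi\rangle|\ge4\lambda^2\tau^2$. One of the four choices of $\sigma$ has the required property.
\end{proof}

\begin{proposition}[Doubling]\label{prop:double}
There is $K_0$ such that the following holds for every $m\ge10$ and $0<t_0\le t(m)$. Let $w_0$ be divergence-free with $\norm{w_0}{L^2}=1$ and $\norm{w_0}{H^6}\le t_0^{-K_0}$. Then there are $t'$ with $t_0^2\le t'-t_0\le t_0^{1+h/3}$, and a divergence-free $\omega\in C_c^\infty((t_0,t')\times\T^3)$ with $\norm\omega{C^m_{t,x}}\le t_0^m$, such that the solution of \eqref{eq:lin} with $w(t_0)=w_0$ satisfies
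\[
\max_{[t_0,t']}\norm w{L^2}=\norm{w(t')}{L^2}=2,\qquad\norm{w(t')}{H^6}\le2(t')^{-K_0}.
\]
Every other $C^k$ norm of $\omega$ is at most $C_{k,m}t_0^{-C_{k,m}}$.
\end{proposition}

\begin{proof}
Suppose first that $\norm\omega{C^{10}}\le1$ and that $\norm w{L^2}$ first reaches $2$ at a time $t'\le2t_0$. The energy estimate and \eqref{eq:bounds} give $t'-t_0\ge t_0^2$. Parabolic smoothing on an interval of length $t_0^C$ before $t'$ gives the $H^6$ bound, with $K_0$ depending only on $\bar u$. This fixes $K_0$. It remains to force the doubling.

We apply Lemma~\ref{lem:transfer} twice, with parameters $(N_i,\tau_i,\lambda_i)$. Let $N_1=t_0^{-K_1}$, with $K_1$ large and fixed. Let $\lambda_1$ be a power of $t_0$ that gives the $C^m$ bound. Put $N_2=N_1/(\lambda_1\tau_1)^2$, and choose $\lambda_2$ in the same way. All these numbers are powers of $t_0$ that do not depend on $w_0$. Take $\Xi$ from Lemma~\ref{lem:adjoint} at $t_1=t_0+\tau_1+\tau_2$, with residual at most $(\lambda_2\tau_2)^2$.

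There are points $x_1,x_2$ and a fixed power $\varrho$ of $t_0$ such that $|w_0|\ge1/2$ on $B(x_1,\varrho)$ and $|\nabla^{\rm sym}\Xi(t_1)|\ge1/2$ on $B(x_2,\varrho)$. The second assertion uses the Korn and Poincar\'e inequalities. We claim that we can achieve
\begin{equation}\label{eq:claim}
\sup_{B(x_2,\varrho)}|w(t_0+\tau_1)|\ge(\lambda_1\tau_1)^2 .
\end{equation}
If $|x_1-x_2|<\varrho$, take $\omega=0$. Otherwise let $\chi\ge0$ be a radial bump of integral one on $B(x_2,\varrho/4)$, and put $\Xi_1=\Pj(\chi e)$ for a unit vector $e$. Let $\mathcal G$ be the Green function of $-\Delta$ on $\T^3$. By the mean value property,
\[
\nabla\Xi_1=\nabla^2\partial_e\mathcal G(\cdot-x_2)\quad\text{on }B(x_1,\varrho/2).
\]
The tensor $\nabla^3\mathcal G$ is analytic off the origin and tends to infinity there. So its order of vanishing is bounded, and its supremum on any such ball is at least $c\varrho^C$. For a suitable $e$ and large $K_1$, Lemma~\ref{lem:transfer} thus applies to $w_0$ and $\Xi_1$. Since $\langle w,\Xi_1\rangle=\int\chi\,e\cdot w$, we obtain \eqref{eq:claim}.

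By \eqref{eq:claim}, Lemma~\ref{lem:transfer} now applies to $w(t_0+\tau_1)$ and $\Xi(t_1)$. Put $\omega=0$ after $t_1$. Up to time $t_1$ we have $\norm w{L^2}<2$. By duality,
\[
(\lambda_2\tau_2)^2\le|\langle w(t_1),\Xi(t_1)\rangle|\le(t_2-t_1)(\lambda_2\tau_2)^2\max_{[t_1,t_2]}\norm w{L^2}.
\]
So $\norm w{L^2}$ reaches $2$ before $t_2\le t_0+t_0^{1+h/3}$.
\end{proof}

\subsection{Non-uniqueness}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume that $t(m)\downarrow0$. Put $t_*=t(10)$. For large $n$, start at time $1/n$ from $\sqrt2\sin(2\pi x_1)e_2$. Apply Proposition~\ref{prop:double} repeatedly to the normalized solution, each time with the largest $m$ allowed by the current time. After finitely many steps we first reach a time $t_n\in[t_*/2,t_*]$. Let $\omega_n$ be the sum of the perturbations used; their time supports are disjoint. Let $w_n$ be the corresponding solution on $[1/n,1]$, scaled so that $\norm{w_n(t_n)}{L^2}=1$.

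An interval $[t,2t]\subset[1/n,t_*/2]$ contains at least $ct^{-h/3}-2$ complete doublings. Hence
\[
\norm{w_n(t)}{L^2}\le C\exp(-ct^{-h/3})\qquad(1/n\le t\le1),
\]
uniformly in $n$. For $t\le t(m)$, the derivatives of $\omega_n$ of order at most $m$ are bounded by $t^m$. On compact subsets of $t>0$, all derivatives of $\omega_n$ and $w_n$ are bounded uniformly in $n$. A subsequence therefore converges smoothly there to a pair $(\omega,w)$ satisfying \eqref{eq:lin} and the same bounds. The normalization gives $w\not\equiv0$. By forward uniqueness for \eqref{eq:lin}, $w$ vanishes on no interval $(0,\delta)$.

By \eqref{eq:bounds} and parabolic regularity, every derivative of $w$ is $O(t^N)$ for every $N$. The same holds for $\omega$. Extended by zero to $t\le0$, both fields are smooth on $[-1,1]\times\T^3$, and so are $\bar u\otimes\omega$ and $\bar u\otimes w$. By \eqref{eq:lin}, the fields
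\[
u^\pm=\bar u+\omega\pm w
\]
solve the Navier--Stokes equations with viscosity $\mu$ and the same smooth force
\[
\bar f=\NS(\bar u,\bar p)+(\partial_t-\mu\Delta)\omega+\diver(\bar u\otimes\omega+\omega\otimes\bar u+\omega\otimes\omega+w\otimes w).
\]
They vanish at $t=-1$ and are smooth outside $(0,0)$.

Since $h<1/100$, the first bound in \eqref{eq:bounds} is dominated by a fixed function in $L^2(\T^3)$, and the second lies in $L^2_{t,x}$. So $u^\pm\in C([-1,1];L^2)\cap L^2(-1,1;H^1)$. The weak formulation and the energy equality hold on either side of $t=0$. By strong continuity in $L^2$ they hold across it.

Finally put $T_*=\mu$, $T=2\mu$, and
\[
u^{(1)},u^{(2)}=\mu^{-1}u^\pm(t/\mu-1,x),\qquad f=\mu^{-2}\bar f(t/\mu-1,x).
\]
This gives viscosity one and proves the theorem for $d=3$. For $d>3$, add zero components and let the fields be independent of $x_4,\dots,x_d$.
\end{proof}

\appendix
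\section{Geometric lemmas}\label{app:geometry}

Both lemmas adapt devices of \cite{OAI}.

\begin{lemma}[Correction of moments]\label{lem:moments}
Suppose that $\Gamma/A$ and $2\sqrt s\,W/A$ are sufficiently close to $1$ on $\cJ\times\Sb$. Add to $\Gamma/A$ a combination of three fixed bumps in $X/X_*\in(1,2)$, and to $X_*^{1/2}W/A$ a combination of two. The map from the five coefficients to the changes of
\[
\Bigl(\frac\psi{AX_*^{1/2}},\ \frac{M_1}{AX_*},\ \frac{M_2}{A^2X_*^{1/2}},\ \frac{M_3}{A^2},\ \frac{X_*M_4}{A^2}\Bigr)\quad\text{at }X=2X_*
\]
has a uniformly invertible derivative at $0$. Hence smooth changes that are small in $C^1(\Sb)$ are attained by smooth coefficients of comparable size in $C^1(\Sb)$.
\end{lemma}

\begin{proof}
The map is a quadratic polynomial. By continuity it suffices to treat $\Gamma=A$ and $W=A/(2\sqrt s)$. The variations of $M_1$, $M_2-A\psi$ and $M_4$ involve only the change of $\Gamma$, with weights proportional to $1$, $s^{-1/2}$ and $s^{-2}$. The change of $W$ enters $\psi$ and $M_3$ with weights proportional to $1$ and $s^{-1/2}$. Both families are linearly independent. For bumps dual to them, the derivative is triangular and invertible. The inverse function theorem gives the last assertion.
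\end{proof}

\begin{lemma}[Loops of shears]\label{lem:loop}
Suppose that a profile is weakly admissible on a compact subset of $X>0$ and admissible on its boundary. Then there is a smooth $\tilde v(\cdot,\varphi)$, periodic in $\varphi$, with mean $v$ and equal to $v$ near the boundary, such that each $\tilde v(\cdot,\varphi)$ is admissible for the original $J$.
\end{lemma}

\begin{proof}
By compactness, $J_\theta+\sigma J_z\ge2\mu+2c_0$ for some $c_0>0$. Let $0<\delta<1$, and let $\chi(\kappa)$ be a cutoff equal to $1$ for $\kappa\le2$ and to $0$ for $\kappa\ge2+\delta/2$. Put
\[
\tilde\kappa=\kappa+\chi^2(2+\delta-\kappa)>2,\qquad\lambda=\sqrt{(\tilde\kappa-\kappa)/a}.
\]
Then $\lambda$ is smooth and bounded independently of $\delta$. For small $\delta$ it vanishes near the boundary.

Let $g_y(\varphi)$ be $(e^{y\sin\varphi}-1)/y$, normalized to have mean zero and variance one. It is smooth in $y\in\mathbb R$. As $|y|\to\infty$, the ratio of the mean of $e^{y\sin\varphi}$ to its standard deviation tends to zero. So $\min_\varphi yg_y=-o(|y|)$. For a large constant $C$, independent of $\delta$, the function
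\[
\tilde\sigma=\sigma+\lambda\,g_{C\lambda J_z}(\varphi)
\]
therefore satisfies $J_\theta+\tilde\sigma J_z\ge2\mu+c_0$. Put $\tilde a=\tilde\kappa/(1+\tilde\sigma^2)$ and $\tilde v=\tilde a(1,\tilde\sigma)$. Where $\chi=0$ we have $\tilde v=v$, which is admissible. Elsewhere $2<\tilde\kappa\le2+\delta$, so \eqref{eq:cone} holds for small $\delta$.

The density $a/\tilde a$ has mean $a(1+\sigma^2+\lambda^2)/\tilde\kappa=1$. Reparametrize the circle with this density. The mean of $\tilde v$ becomes the original mean of $a(1,\tilde\sigma)$, which is $v$.
\end{proof}

\section{Exact solutions}\label{app:exact}

\begin{lemma}[Heat solutions]\label{lem:heat}
For $\gamma<1$ there is a solution $\mathcal H_\gamma=s^\gamma F_\gamma(\mu t/s)$ of $\partial_t\mathcal H=2\mu s\,\partial_s^2\mathcal H$ on $s>0$, $t\in\mathbb R$. Here $F_\gamma(x)$ is smooth in $(\gamma,x)$ and $F_\gamma(0)=1$.
\end{lemma}

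\begin{proof}
Take the real part of
\[
\int_0^{e^{i\pi/4}\infty}e^{-y}y^{-\gamma}(s-2\mu ty)^\gamma\,dy,
\]
divided by $\int_0^\infty e^{-y}y^{-\gamma}dy$. On the ray of integration, $|s-2\mu ty|\ge s/\sqrt2$. This gives smoothness. Applied to the integrand, $\partial_t-2\mu s\partial_s^2$ gives
\[
2\mu\gamma\,\partial_y\bigl(e^{-y}y^{1-\gamma}(s-2\mu ty)^{\gamma-1}\bigr),
\]
whose integral vanishes.
\end{proof}

\begin{lemma}[Analytic core]\label{lem:core}
Let $h>0$. Let $\Omega_0>0,W_0,P_0,\phi$ be analytic on $\Sb$, of degrees $-1-h$, $-1/2-h$, $-1-2h$ and $0$. Put $S=-q(\partial_t+W_0\partial_z)\phi$ and $y=\Lambda X/\mu$, and fix $y_1$. For large $\Lambda$ and $0<\mu\le\mu(\Lambda)$, system \eqref{eq:slender} with $R=0$ has a homogeneous solution on $y\le y_1$ with axis values $(\Omega_0e^{\Lambda\phi},W_0,P_0)$. With all derivatives on $[0,y_1]\times\Sb$,
\[
\begin{gathered}
\Omega=\Omega_0e^{\Lambda\phi}\bigl(\mathcal B(Sy)+O(\Lambda^{-1})\bigr),\qquad(W,P)=(W_0,P_0)+O(\Lambda^{-1}),\\
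\mathcal B(x)=\sum_{k\ge0}\frac{(-x/2)^k}{k!\,(k+1)!}.
\end{gathered}
\]
For small $q$, there is also a smooth axisymmetric solution of $\NS=0$ on $y\le y_1$ with the same axis values. Its normalized fields differ from these by $O(q^{2h})$, with all normalized derivatives.
\end{lemma}

\begin{proof}
Put $r=\sqrt{\mu/\Lambda}\,\varrho$, $u_r=\sqrt{\mu/\Lambda}\,V$ and $\Omega=e^{\Lambda\phi}F$. Let $\cI_kf=\varrho^{-k}\int_0^\varrho\varrho^kf\,d\varrho$. The equations with their axis values are
\begin{align*}
V&=-\cI_1\partial_zW,\qquad P=P_0+\mu\Lambda^{-1}e^{2\Lambda\phi}\,\cI_0(\varrho F^2),\\
W&=W_0+\Lambda^{-1}\cI_0\bigl(VW+\cI_1[\partial_tW+\partial_z(W^2+P)]\bigr),\\
F&=\Omega_0+\cI_0\cI_3[(\phi_t+W\phi_z)F]+\Lambda^{-1}\cI_0\bigl(VF+\cI_3[\partial_tF+\partial_z(WF)]\bigr).
\end{align*}
Let $x\in\mathbb R^2$ be the displacement of $(z,t)$ from a point of $\Sb$. On power series in $(\varrho,x)$ use the norm
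\[
\Bigl\|\sum c_{n\beta}\varrho^nx^\beta\Bigr\|=\sum|c_{n\beta}|\,\varrho_1^n\delta^{|\beta|}\frac{n!\,\beta!}{(n+|\beta|)!}.
\]
Multinomial coefficients are supermultiplicative, so this defines a Banach algebra. Its elements are analytic on $|\varrho|/\varrho_1+(|x_1|+|x_2|)/\delta<1$. Take $\varrho_1$ large in terms of $y_1$, and $\delta$ so small that the data belong to the algebra.

On monomials one checks that $\cI_k\partial_z$ and $\cI_k\partial_t$ have norm at most $\varrho_1/\delta$. On series divisible by $\varrho^n$, the operator $\cI_k$ has norm at most $\varrho_1/(n+1)$. Thus the right sides are continuous polynomial maps of $(W,F)$. Moreover, $F\mapsto\cI_0\cI_3(cF)$ has spectral radius zero for every $c$ in the algebra.

Treat $\Lambda^{-1}$ and the element $\mu\Lambda^{-1}e^{2\Lambda\phi}$ as independent parameters. When both vanish, the solution is $W=W_0$, $F=\Omega_0\mathcal B(Sy)$, and the linearized system is triangular and invertible. The implicit function theorem gives a solution with the stated estimates.

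For the exact equations, rescale a neighbourhood of $q=q_*$ to $q=1$, and put $e=q_*^{2h}$. The equations for $\Omega$ and $W$ acquire the terms $e\mu\,\partial_z^2\Omega$ and $e\mu\,\partial_z^2W$. The radial equation becomes
\[
P_r=r\Omega^2-e\bigl[\partial_tu_r+\partial_z(Wu_r)+r^{-1}\partial_r(ru_r^2)+\mu\,\partial_r\partial_zW-e\mu\,\partial_z^2u_r\bigr].
\]
After integration, the new part of $P$ is $e(P_1+\partial_zP_2)$, where $P_1,P_2$ are continuous polynomial maps into the algebra. The pressure enters only through $\cI_0\cI_1\partial_zP$, and $\cI_0\cI_k\partial_z^2$ is bounded. So for fixed $\Lambda,\mu$ the implicit function theorem applies for small $e$, and the solution changes by $O(e)$.

In both systems the coefficients of $\varrho^n$ are determined recursively by the axis values. Hence the local solutions agree on overlaps, $W,F,P$ are even in $\varrho$, and the solution with $e=0$ is homogeneous. A finite cover of $\Sb$ completes the proof.
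\end{proof}

\end{document}
```

Correction to the listing: replace the malformed last `\bibitem` line with the entries below.

```latex
\bibitem{HWY} T. Y. Hou, Y. Wang and C. Yang, Nonuniqueness of Leray--Hopf solutions to the unforced incompressible 3D Navier--Stokes equation, arXiv:2509.25116.
\bibitem{JS} H. Jia and V. \v Sver\'ak, Are the incompressible 3d Navier--Stokes equations locally ill-posed in the natural energy space?, \emph{J. Funct. Anal.} 268 (2015), 3734--3766.
\bibitem{Lad} O. A. Ladyzhenskaya, Sixth problem of the millennium: Navier--Stokes equations, existence and smoothness, \emph{Russian Math. Surveys} 58 (2003), 251--286.
\bibitem{LR} Z. Lei and X. Ren, A simplified proof of finite-time blowup of Navier--Stokes with smooth forcing, arXiv:2611.41379.
\bibitem{LS} S. Leibovich and K. Stewartson, A sufficient condition for the instability of columnar vortices, \emph{J. Fluid Mech.} 126 (1983), 335--356.
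\bibitem{Leray} J. Leray, Sur le mouvement d'un liquide visqueux emplissant l'espace, \emph{Acta Math.} 63 (1934), 193--248.
\bibitem{OAI} OpenAI, Finite time blowup for Navier--Stokes, preprint, 2026.
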